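\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\mpc}{\textsf{MPC}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\avg}{avg}

\title{Massively Parallel Maximal Independent Set Without Randomness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give \textit{deterministic} algorithms for Maximal Independent Set (MIS) that take a sublogarithmic number of rounds on every graph in the model of Massively Parallel Computation (MPC).

\textbf{Linear MPC}: We compute an MIS in $O(\log\log n)$ rounds with linear global space, and in $O(\log\log\Delta)$ rounds of the Congested Clique. This matches the randomized bound of Ghaffari, Gouleakis, Konrad, Mitrovi\'c, and Rubinfeld~[PODC'18]. It improves exponentially on the deterministic bound of Czumaj, Davies, and Parter~[TALG'21], and it answers a question raised by Giliberti and Parsaeian~[DISC'24].

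\textbf{Sublinear MPC}: We give the first uniform deterministic MIS algorithm with $o(\log n)$ rounds. It takes $\tilde O(\log^{2/3}n)$ rounds and polynomial global space. With an advice string that does not depend on the graph, $\tilde O(\sqrt{\log n})$ rounds and $O(n^\eps(n+m))$ global space suffice. This matches the randomized round complexity of Ghaffari and Uitto~[SODA'19].

All three algorithms use lookup tables that depend only on $n$. The uniform ones find their tables by exhaustive search, within local memory but in exponential time.
\end{abstract}

\section{Introduction}
This paper gives faster deterministic parallel algorithms for \textit{Maximal Independent Set}. The input is a graph $G=(V,E)$ with $n$ vertices, $m$ edges, and maximum degree $\Delta$. The task is to find pairwise non-adjacent vertices such that every other vertex has a neighbor among them. Allowing distance two instead of one gives the easier $2$-ruling set problem.

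\subparagraph{\mpc\ Model}
In this model \cite{KSV10,GSZ11}, the input is spread over machines that work in synchronous rounds. In a round, a machine may compute for an unlimited time, and may send and receive as many $O(\log n)$-bit words as it can store. Local memory is $O(n)$ words in the \textit{linear} regime and $O(n^\alpha)$ words in the \textit{sublinear} regime, for a constant $\alpha\in(0,1)$. The \textit{global space} is the memory of all machines together. We call an algorithm \textit{uniform} if one program serves all $n$ and all its scratch work fits in local memory. In the related Congested Clique, each vertex is a processor, and every pair of processors exchanges one word per round.

\subparagraph{Linear MPC}
With randomness, an MIS can be found in $O(\log\log\Delta)$ rounds \cite{GGKMR18}. Deterministically, the Congested Clique bound of $O(\log^2\Delta)$ \cite{CPS17} was improved to $O(\log\Delta)$ in \cite{CDP21a}, and the best bound in linear \mpc\ is also logarithmic. Giliberti and Parsaeian \cite{GP24} derandomized the constant-round $2$-ruling set algorithm of \cite{CKPU23}. They named sublogarithmic deterministic MIS as the other main challenge in this regime.

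\subparagraph{Sublinear MPC}
Here the randomized bound is $\tilde O(\sqrt{\log n})$ \cite{GU19}, where $\tilde O$ hides $\poly(\log\log n)$ factors. The deterministic bounds are logarithmic in $\Delta$ on general graphs \cite{CDP21a,CDP21b}. Faster algorithms are known for graphs of small degree \cite{CDP21b} or small arboricity \cite{FGG23}. For $2$-ruling sets, \cite{GP24} achieved $\tilde O(\sqrt{\log n})$ rounds, later improved to $\tilde O(\log^{1/3}n)$ \cite{JKPS25}. The gap for MIS is still listed as open in \cite{CDMV26}.

\subparagraph{Other Related Work}
Czumaj, Davies, and Parter \cite{CDP21b} showed that randomness can be removed from \mpc\ algorithms if one allows \textit{both} non-uniform advice and a polynomial increase in global space. Each of our theorems dispenses with at least one of the two. In the LOCAL model, even randomized MIS needs $\Omega(\log n/\log\log n)$ rounds \cite{KS26}.

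\subsection{Our Contribution}

\subparagraph{Linear MPC Regime}
We close the gap between the known deterministic and randomized round complexities, as functions of $n$, with optimal global space.

\begin{theorem}\label{thm:linear}
A uniform deterministic linear \mpc\ algorithm computes an MIS in $O(\log\log n)$ rounds with $O(n+m)$ global space. In the Congested Clique, an MIS can be computed deterministically in $O(\log\log\Delta)$ rounds.
\end{theorem}

The only step of the \mpc\ algorithm that takes superpolynomial time is a search for $O(n)$ words of tables, which does not look at the graph. Tables drawn at random are, with high probability, valid for all $n$-vertex graphs at once. A similar choice between exhaustive search and hard-wired tables appears in \cite{CDP21b}.

\subparagraph{Sublinear MPC Regime}
We break the logarithmic barrier on general graphs in two ways. Both theorems hold for every constant $\alpha\in(0,1)$.

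\begin{theorem}\label{thm:uniform}
A uniform deterministic sublinear \mpc\ algorithm computes an MIS in $O(\log^{2/3}n\cdot\log\log n)$ rounds with polynomial global space.
\end{theorem}

\begin{theorem}\label{thm:advice}
For every constant $\eps>0$, a deterministic sublinear \mpc\ algorithm computes an MIS in $O(\sqrt{\log n}\cdot\log\log n)$ rounds with $O(n^\eps(n+m))$ global space, given an advice string that depends only on $n,\alpha,\eps$. The advice is stored across the machines and counts toward the space bounds.
\end{theorem}

Theorem~\ref{thm:advice} solves MIS in the number of rounds, as a function of $n$, that \cite{GP24} needs for $2$-ruling sets. We do not know how to build any of our tables in polynomial time, or how to obtain the bounds of Theorem~\ref{thm:advice} uniformly. Constants have not been optimized.

\subsection{MIS: Technical Overview}
A \textit{phase} finds an independent set whose removal, together with its neighbors, divides the number of edges by about $K$. For this overview, let the graph be $D$-regular.

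\subsubsection{Linear Memory Regime}
\subparagraph{Randomized Phase}
Sample each vertex with probability $1/Q=\poly(K)/D$ and run random greedy on the sample \cite{ACGMW15,GGKMR18}. The analysis needs each sampled vertex to be independent of all earlier decisions. Bounded independence does not provide this, and fixing a fresh seed for each halving takes $\log K$ sequential steps.

\subparagraph{Deterministic Phase}
We look for one list of samples that is good on average for \textit{every} graph. The quality of a sample is, after some repair, a Lipschitz function of $n/Q$ independent choices. It therefore deviates with probability $\exp(-n/(Q\poly(K)))$. There are $\exp(O(nD\log n))$ graphs, so a list of $Q^2\poly(K)$ samples suffices. Each sample induces about $m/Q^2$ edges. Thus \textit{all samples together} have only $m\poly(K)$ edges.

Two obstacles remain: the list does not fit on a machine, and we cannot afford to check each sample against the whole graph. We overcome both by writing each random choice as $O(1)$ digits and drawing each digit from a much smaller table. A second sample of \textit{witnesses} measures the remaining edges. Witnesses can be misleading for one sample, but averages over the table are always accurate. These averages are enough to fix the digits one at a time by conditional expectations. As edges disappear, the freed space pays for a larger $K$, which grows doubly exponentially as in \cite{ASSWZ18}.

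\subsubsection{Strongly Sublinear Memory Regime}
\subparagraph{With Advice}
We replace greedy by $O(\log K)$ steps of Luby's algorithm on the sample. These steps depend on balls of size $2^{O(\log^2K)}$, which fit on a machine for $\log K=\Theta(\sqrt{\log n})$, as in \cite{GU19}.

\subparagraph{Without Advice}
A small machine can only search for tables that fool tests with short descriptions. Our test is not of this kind: the sample decides which way a search through the ball goes, so the test may depend on the entire graph. The main idea is a \textit{depth reduction}. We keep a denser sample, and explore it by a tree of random neighbor queries. We then switch these queries, one at a time, from the whole graph to the sample. Each switch is controlled by a test whose description is only about quadratic in the degree, and working digit by digit keeps that degree small. The denser sample has balls of size $2^{O(\log^3K)}$, which explains the exponent $2/3$.

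\subparagraph{Further Comparison}
The union bound over inputs goes back to Adleman \cite{Adl78}. Grossman and Moshkovitz \cite{GM16} showed how to avoid its overhead for several sequential problems on dense graphs. Sampling in stages appears in \cite{CDP21a,GP24}, where each stage preserves degrees. Our stages preserve the outcome of many adaptive steps. Generators found by exhaustive search are used in \cite{CDP21b} for graphs whose balls already fit on a machine. The Lipschitz extension from bounded-degree graphs is borrowed from differential privacy \cite{BBDS13,KNRS13}.

\section{Preliminaries}
Throughout, $n$ is the number of vertices of the input and is sufficiently large, while $m$ counts the edges of the current graph. Logarithms are binary, and $e(X)$ is the number of edges of a graph $X$. The \textit{residual graph} of an independent set $I$ is $G-N[I]$. Adding an MIS of it to $I$ gives an MIS of $G$. Real numbers are rounded to $O(\log n)$ bits, and we ignore the resulting inverse-polynomial errors.

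\subparagraph{Primitives in MPC}
Sorting, prefix sums, and aggregation take $O(1)$ deterministic rounds and linear global space \cite{GSZ11}. In a graph of maximum degree $d$, all balls of radius $\rho$ can be collected in $O(\log\rho)$ rounds with $d^{O(\rho)}$ space per vertex \cite{LW10,GU19}. The Congested Clique simulates a linear \mpc\ round with $O(n^2)$ global space in $O(1)$ deterministic rounds \cite{Len13}.

\subparagraph{Derandomization Framework}
Besides Chernoff bounds, we use two standard inequalities. A function of $t$ independent variables, each of which changes it by at most $c$, deviates from its mean by $y$ with probability at most $2\exp(-2y^2/(tc^2))$ (McDiarmid). For a martingale with $t$ increments bounded by $c$, the bound is $2\exp(-y^2/(2tc^2))$ (Azuma).

If an objective is a sum of terms that single machines can evaluate from an $O(\log n)$-bit seed, then a seed no worse than the average can be found in $O(1)$ rounds \cite{CPS17,CDP21a}. We apply this to one step of Luby's algorithm \cite{Lub86,ABI86}. Given $4\le K\le n$, call an edge $uv$ \textit{long} if $\deg(v)\ge K^3\deg(u)$.

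\begin{lemma}\label{lem:luby}
In $O(1)$ deterministic rounds one can find an independent set whose residual graph retains, as desired, either (a) at most $(1-\Omega(1))m$ edges, or (b) $O(m/K)$ of the long edges of $G$. This holds in linear \mpc\ with global space $O(n+m)$. For $K=n^{o(1)}$, it also holds in sublinear \mpc\ with global space $O(n^\eps(n+m))$.
\end{lemma}
\begin{proof}
Order the non-isolated vertices by degree, breaking ties by ID. Mark them pairwise independently, where the probability $p_u$ is the largest power of two that is at most $\gamma/\deg(u)$. Let $I$ contain the marked vertices with no marked later neighbor. Let $A_v$ count the marked neighbors of $v$. Let $B_v$ count the marked pairs $(u,w)$ with $u\in N(v)$ and $w$ a later neighbor of $u$. Put $\mu_v=\E[A_v]$, $c_v=1/(1+\mu_v)$, and
\[
U_v=(1-c_vA_v)^2+2c_vB_v\ge0 .
\]
If $v$ has no neighbor in $I$, then $B_v\ge A_v$ and so $U_v\ge1$. From $\E[A_v^2]\le\mu_v+\mu_v^2$ and $\E[B_v]\le\gamma\mu_v$ we get $\E[U_v]\le(1+2\gamma\mu_v)/(1+\mu_v)$. Our objective is $\sum_{v\in V'}\deg(v)U_v$ for a suitable set $V'$.

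For (a), let $\gamma=1/4$. Let $V'$ contain each $v$ with at least $\deg(v)/3$ neighbors of degree at most $\deg(v)$. These vertices touch half of the edges \cite{ABI86}. They have $\mu_v\ge1/24$, so $\E[U_v]\le 49/50$. For (b), let $\gamma=1/K$. Let $V'$ contain each $v$ that is the higher endpoint of at least $\deg(v)/K$ long edges. Then $\mu_v\ge K/2$, so $\E[U_v]\le4/K$. At most $2m/K$ long edges have their higher endpoint outside $V'$.

In linear \mpc, each square is evaluated by the machine holding $N(v)$, and the rest is a weighted sum over edges. So we can fix the seed.

In sublinear \mpc, we round the $p_u$ gradually. The expected objective is a multilinear quadratic polynomial in them, and can be evaluated by aggregation. Its quadratic part has nonnegative coefficients and is initially at most $4m$. Let $t\approx n^\delta$ be a power of two, for a small constant $\delta$. A step multiplies each nonzero $p_u$ by $t_u=\min\{t,1/p_u\}$ with probability $1/t_u$, and sets it to zero otherwise. After $O(1)$ steps all values are $0$ or $1$. To make these choices, view each ID as a constant-degree polynomial $h_u$ over the field of size $t^4$, and use the value $y_1h_u(y_2)+y_3$ for random $y_1,y_2,y_3$. A step preserves each $p_u$ in expectation, and increases each $p_up_w$ by a factor of at most $1+\zeta$, where $\zeta=O(t^{-2})$. Weight the quadratic part by $1+\zeta$ for each remaining step, try all $t^{12}$ seeds in parallel, and keep the best. The total loss is $O(\zeta m)$, which is negligible.
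\end{proof}

\section{Deterministic MIS in Linear MPC}\label{sec:linear}
We begin with the objects used in a phase. They are shared with Section~\ref{sec:sublinear}, so we keep several parameters open:
\begin{itemize}
\item a constant integer $r$, on which hidden constants may depend;
\item a power of two $K$ with $\log n\le K\le n$;
\item two powers of $K$, denoted $\kappa$ and $\tau$, with $K^{10}\le\kappa\le\tau$;
\item a positive integer $j\le K-2$.
\end{itemize}

\begin{definition}[Window]
For an integer $a$ with $K^a\ge\tau$, let $D=K^{a+4}$. Let $V_a$ contain the vertices whose degree at the start of the phase is in $[K^a,D)$. We call $V_a$ a window if $|V_a|\ge D/K^5$. Let $q$ be the largest power of two with $Q:=q^r\le D/\kappa$. Let $M$ be the least power of two with $\nu:=MQ\ge|V_a|$, and put $p=K^{10}Q/D$. We pad the window with isolated dummy vertices and index it by $[M]\times[q]^r$. Thus a vertex has a block number and $r$ digits.
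\end{definition}

We add the subscript $a$ when discussing several windows. Note that $\kappa\le D/Q<2^r\kappa$, $Q\le n$, $M\ge K^5$, and $\nu<2|V_a|$. Each vertex lies in at most four windows, so
\begin{equation}\label{eq:volume}
\sum_a \nu_aD_a/K^5\le 16m/K .
\end{equation}
Our aim is to leave $O(\nu D/K^5)$ edges per window, on average.

\begin{definition}[Pattern]
The slots of a window form the set $S=[M]\times[j+2]$, of size $s$. The first $j$ layers form the set $C$ of candidates. The last two layers, $W_1$ and $W_2$, are the witnesses. An array $x\in[q]^{S\times[r]}$ makes each slot $\sigma=(\iota,t)$ select the vertex $(\iota,x_{\sigma,1},\dots,x_{\sigma,r})$. A pattern is any graph on $S$. In the pattern of $x$, two slots are adjacent if their vertices are.
\end{definition}

For a pattern $X$ and $J\subseteq C$, let $\res(X,J)$ count the edges between $W_1$ and $W_2$ with neither endpoint adjacent to $J$. Suppose that the candidate entries are fixed, that $J$ selects an independent set $I$, and that the witness entries are uniform. Then
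\begin{equation}\label{eq:witness}
\E[\res(X,J)]=2\,e(G[V_a]-N[I])/Q^2 .
\end{equation}
For a uniform array, the degree of a slot, given its own vertex, is a sum of independent indicators with mean at most $KD/Q$. The same holds for the number of its witness neighbors when only the witness entries are uniform. To keep track of memory, we charge each pattern for its size:
\[
z(X)=(\kappa s+e(X))/K^7 .
\]
A uniform array has $\E[z(X)]=O(M\kappa/K^5)$.

A \textit{row} is a map $\phi:S\to[q]$. A \textit{lift} is a graph $H$ on $S\times[q]$ with no edge between two copies of one slot. We write $H[\phi]$ for the pattern induced by $\{(\sigma,\phi(\sigma)):\sigma\in S\}$.

\begin{definition}[Scheme]\label{def:scheme}
A scheme consists of a list $\T$ of $L$ rows, a list $\Pi$ of strings, and nonnegative functions $F_0,\dots,F_r$ and $\tilde F_1,\dots,\tilde F_r$ on patterns. Each $\pi\in\Pi$ determines, from $X[C]$ alone, an independent set $J_\pi$ of $X[C]$. With $\Phi_i=F_i+z$ and $\tilde\Phi_i=\tilde F_i+z$, we require the following, for every graph of maximum degree at most $D$ on $[M]\times[q]^r$.
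\begin{itemize}
\item[(S1)] For every lift $H$ and every $i$, the means of $\Phi_i(H[\phi])$ over $\T$ and over all rows differ by a factor of at most $2$. Any two slots take each pair of values in a $(1\pm\frac14)/q^2$ fraction of $\T$.
\item[(S2)] On every pattern, $\Phi_i=O(\tilde\Phi_i)$ and $\tilde\Phi_i=O(\Phi_{i-1})$.
\item[(S3)] A uniform array has $\E[\Phi_0(X)]=O(M\kappa/K^5)$.
\item[(S4)] For any fixed candidate entries and uniform witness entries, $\E[\avg_{\pi\in\Pi}\res(X,J_\pi)]=O(\E[\Phi_r(X)])$. Each slot lies in $J_\pi$ for an $O(p)$ fraction of $\Pi$.
\end{itemize}
\end{definition}

The analysis follows the costs $\Phi_i$, while the algorithm evaluates only their proxies $\tilde\Phi_i$.

\subsection{The Algorithm}\label{sec:algorithm}
A phase first applies Lemma~\ref{lem:luby}(b). It then processes $27$ batches in turn. A batch consists of the windows $V_a$ with a given residue of $a$ modulo $27$, and these windows are disjoint. Vertices removed earlier in the phase become dummies. Each batch runs the following two steps, using a scheme for each window.

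\subparagraph{Selection Step}
In stage $i=1,\dots,r$, we fix the $i$-th digit of every candidate. Witness entries are never fixed. After stage $i$, with all unfixed entries uniform, define $P_{a,i}=\E[\Phi_i(X)]$ for window $a$. Define also the conflict term
\[
\Psi_i=\sum_{a<a'}p_ap_{a'}D_a^2\sum_{\sigma\in C_a,\ \sigma'\in C_{a'}}\Pr[\sigma\text{ and }\sigma'\text{ select adjacent vertices}].
\]
In stage $i$, each window computes a score $\hat P_a(\phi)$ for every $\phi\in\T_a$, as follows. Set the $i$-th candidate digits according to $\phi$. Fill the remaining unfixed entries of each of the $r$ columns from one row of $\T_a$. The score is the average of $\tilde\Phi_i$ over these $L^r$ fillings.

Next, choose a row $\phi_a$ for each window so that $\sum_aQ_a^2\hat P_a(\phi_a)+\Psi_i$ is at most its average over independent choices. Each term depends on at most two windows. So one machine can collect the tables of their values and choose the rows in turn, by conditional expectations.

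\subparagraph{Extraction Step}
Now each $\pi\in\Pi_a$ gives an independent set $I_{a,\pi}$ of window $a$, from which we discard dummies. In the same way, choose strings $\pi_a$ so that
\begin{equation}\label{eq:final}
\sum_a e(G[V_a]-N[I_{a,\pi_a}])+\sum_{a<a'}D_a^2\cdot|E(I_{a,\pi_a},I_{a',\pi_{a'}})|
\end{equation}
is at most its average. Drop each chosen vertex that has a chosen neighbor in a higher window. Add the others to the output, and remove them and their neighbors from the graph.

\subsection{Analysis}
We first show that any scheme yields a good phase. We then construct a scheme, and finally implement it.

\begin{lemma}\label{lem:scores}
In stage $i$, if a window chooses $\phi$, then $P_{a,i}=O(\hat P_a(\phi))$. Moreover, $\avg_{\phi\in\T}\hat P_a(\phi)=O(P_{a,i-1})$.
\end{lemma}
\begin{proof}
Consider a group of entries in one column, and fix the rest of the array. Define a lift in which $(\sigma,y)$ stands for the vertex that $\sigma$ selects when its entry in the group is $y$. If $\sigma$ has no entry in the group, all its copies stand for the same vertex. By (S1), filling the group from a random row of $\T$ instead of uniformly changes the expectation of each cost by a factor of at most $2$.

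A score uses $r$ independently filled groups. Replacing them one at a time shows that $P_{a,i}$ is at most $2^r$ times the average of $\Phi_i$ over the fillings. A random $\phi$ fills one more group. So the average of $\Phi_{i-1}$ over $\phi$ and the fillings is at most $2^{r+1}P_{a,i-1}$. Both claims now follow from (S2).
\end{proof}

\begin{lemma}\label{lem:phase}
In every batch and for every $i$, we have $\sum_aQ_a^2P_{a,i}+\Psi_i=O(m/K)$. After the phase, only $O(m/K)$ edges remain between vertices whose degrees were at least $\tau$ at its start.
\end{lemma}
\begin{proof}
By (S3), $Q^2P_{a,0}=O(\nu D/K^5)$. A vertex is selected by $j/Q$ candidates in expectation, and $pj/Q\le K^{11}/D$. At most $\nu_aD_a$ edges leave window $a$, and every higher window in the batch has $D_{a'}\ge K^{27}D_a$. Hence
\[
\Psi_0\le\sum_a\nu_aD_a\cdot D_a^2\cdot\frac{K^{11}}{D_a}\cdot\frac{K^{11}}{K^{27}D_a}=\sum_a\frac{\nu_aD_a}{K^5}.
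\]
With \eqref{eq:volume}, this proves the first claim for $i=0$. By the frequency bound in (S1), the average of $\Psi_i$ over the choices of rows is at most $2\Psi_{i-1}$. By Lemma~\ref{lem:scores}, each of the $r$ stages therefore loses only a constant factor.

By (S4) and \eqref{eq:witness}, the average of \eqref{eq:final} is $O(\sum_aQ_a^2P_{a,r}+\Psi_r)=O(m/K)$. Dropping a vertex of window $a$ restores at most $D_a^2$ edges of that window. So \eqref{eq:final} bounds the number of edges left inside the windows of the batch. The vertices that are not dropped are independent.

Finally, an edge between vertices of degree at least $\tau$ is either long or lies inside some $V_a$. Lemma~\ref{lem:luby} handles the long edges. The sets $V_a$ that are too small to be windows contain at most $\sum_a|V_a|K^{a-1}\le8m/K$ edges.
\end{proof}

\subparagraph{Schemes from Stable Rules}
For the rest of this section, $\kappa=K^{10}$ and $\theta=K^{12}$. Split the edges of a pattern into two classes: those inside $C$, and all others. A pattern is \textit{sparse} if each class has maximum degree at most $\theta$. Let $\dist(X,Y)$ be the least number of slots that cover all edges on which $X$ and $Y$ differ. This is a metric.

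\begin{definition}[Stable Rule]
A rule maps $X[C]$ and a string $\pi$ of at most $s$ independent random words to an independent set $J(X,\pi)\subseteq C$. For a uniform array and random $\pi$, the selected vertices must leave $O(\nu D/K^5)$ edges of the window in expectation. The rule is $\Gamma$-stable if, for all sparse $X$ and $Y$:
\begin{itemize}
\item[(i)] $\E|J(X,\pi)\triangle J(Y,\pi)|\le\Gamma\dist(X,Y)$;
\item[(ii)] $\E|J(X,\pi)\triangle J(X,\pi')|\le\Gamma$ whenever $\pi,\pi'$ share a fixed prefix, have any two fixed values in the next position, and share a random suffix.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:stable}
A $\Gamma$-stable rule with $1\le\Gamma\le\poly(n)$ yields a scheme with $L=\beta q^2$ and $|\Pi|=\beta$, where $\beta=(K\Gamma)^{O(1)}$. Randomly drawn lists $\T$ and $\Pi$ work with probability $1-n^{-\omega(1)}$.
\end{lemma}
\begin{proof}
\textit{Costs.} For sparse $X,Y$ and any $J,J'\subseteq C$, we have
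\begin{equation}\label{eq:lip}
\res(X,J)-\res(Y,J')\le\theta^2\bigl(2\dist(X,Y)+|J\triangle J'|\bigr).
\end{equation}
To see this, let $A$ cover the differing edges. An edge counted in the first term but not the second either meets $A$, or is an edge of $Y$ with an endpoint adjacent in $Y$ to a candidate in $A\cup(J'\setminus J)$.

Let $f(X)=\E_\pi[\res(X,J(X,\pi))]$ and $\Lambda=\theta^2\lceil\Gamma+2\rceil$. By \eqref{eq:lip} and (i), $f$ is $\Lambda$-Lipschitz on sparse patterns. For $0\le i\le r+1$, set
\[
\lambda_i=\Lambda^{3^{r+1-i}},\qquad F_i(X)=\min_{Y\text{ sparse}}\bigl(f(Y)+\lambda_i\dist(X,Y)\bigr),\qquad \beta=\lambda_0^2\theta^2 .
\]
Each $F_i$ is $\lambda_0$-Lipschitz on \textit{all} patterns. Taking $Y$ empty shows that $F_i\le\lambda_0s$.

\textit{The list $\T$.} Draw $L=\beta q^2$ uniform rows. Fix $i$ and a lift $H$ with $h$ edges. The average of $F_i(H[\phi])$ over $\T$ depends on $Ls$ independent entries, each of which changes it by at most $\lambda_0/L$. Put $y=\frac14(s+h/(\theta q^2))$. By McDiarmid's inequality, the average deviates from its mean by more than $y$ with probability at most
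\[
2\exp\bigl(-2y^2L/(s\lambda_0^2)\bigr)\le2\exp\bigl(-\theta(s+h)/8\bigr).
\]
There are $n^{O(h)}$ lifts with $h$ edges, and $\theta\ge\log^{12}n$. So with probability $1-n^{-\omega(1)}$ no such deviation occurs. The frequency bound in (S1) follows from a Chernoff bound, since each count has mean $\beta$. It implies that $\T$ preserves $\E[z(H[\phi])]$ up to a factor $1\pm\frac14$. As $y\le\frac14\E[z(H[\phi])]$, we obtain (S1).

\textit{The list $\Pi$.} Draw $\beta$ random strings, and let $\tilde f(X)$ be the average of $\res(X,J(X,\pi))$ over them. For sparse $X$, revealing their words in order gives a martingale with at most $\beta s$ increments. By (ii) and \eqref{eq:lip}, each is bounded by $\Lambda/\beta$. Thus $|\tilde f(X)-f(X)|>s/2$ has probability at most $2\exp(-\beta s/(8\Lambda^2))\le2\exp(-\theta^2s/8)$. There are at most $(s+1)^{2\theta s}$ sparse patterns. So with probability $1-n^{-\omega(1)}$, we have $|\tilde f-f|\le s/2$ on all of them.

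\textit{Proxies.} We \textit{clean} $X$ with parameter $\lambda=\lambda_i$, for $1\le i\le r+1$. In each edge class separately, first take the slots of degree above $\lambda\theta$. Then take the slots whose degree among the remaining slots exceeds $\theta$. This gives a set $Z_C$ for the class inside $C$ and a set $Z_W$ for the other class. Let $Z=Z_C\cup Z_W$. Obtain $X^\circ$ by deleting all edges that meet $Z_C$, and all edges of the second class that meet $Z_W$. Then $X^\circ$ is sparse and $\dist(X,X^\circ)\le|Z|$. Both $Z_C$ and $X^\circ[C]$ depend only on $X[C]$. Define
\[
\tilde F_i(X)=\tilde f(X^\circ)+\lambda_i|Z| .
\]
Let $Y$ attain $F_{i-1}(X)$, and let $A$ be a cover of size $t=\dist(X,Y)$. A slot taken in the second step is in $A$, or is adjacent to a slot of $A$ that survived the first step. Hence $|Z|\le2e(X)/(\lambda\theta)+2(1+\lambda\theta)t$. Since $\lambda_{i-1}=\lambda^3$ and $\lambda\ge\Lambda\ge\theta^2$,
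\[
F_i(X)\le f(X^\circ)+\lambda|Z|\le f(Y)+\lambda t+2\lambda|Z|\le F_{i-1}(X)+4e(X)/\theta .
\]
Together with $|\tilde f-f|\le s/2$ and $z(X)\ge s+e(X)/\theta$, this gives (S2), also for $i=r+1$.

\textit{Start and end.} For a uniform array, expected degrees are at most $2^rK^{11}$. So $X$ is sparse with probability $1-n^{-\omega(1)}$, and in that case $F_0(X)\le f(X)$. By \eqref{eq:witness} and the definition of a rule, $\E[f(X)]=O(M\kappa/K^5)$. This proves (S3).

For (S4), clean with $\lambda_{r+1}$ and let $J_\pi=J(X^\circ,\pi)\setminus Z_C$. This set is independent in $X$. With probability $1-n^{-\omega(1)}$, every witness has at most $\theta$ witness neighbors. In that case
\[
\res(X,J_\pi)\le\res(X^\circ,J(X^\circ,\pi))+\theta|Z| .
\]
The average over $\Pi$ is then at most $\tilde F_{r+1}(X)=O(\Phi_r(X))$. The last condition in (S4) is trivial, because $p>2^{-r}$.
\end{proof}

\subparagraph{The Greedy Rule}
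Let $j=1$. The string $\pi$ lists $T=M/K^5$ independent uniform candidates. All candidates start alive. When a listed candidate is alive, it joins $J$, and it and its neighbors die. The next lemma adapts the residual sparsity of random greedy \cite{ACGMW15,GGKMR18} and its low sensitivity \cite{CHK16}.

\begin{lemma}\label{lem:greedy}
Greedy is a $3\theta$-stable rule.
\end{lemma}
\begin{proof}
Reveal the vertex of a slot when the slot is first listed. After $t$ steps, consider the graph induced by the undominated vertices in unrevealed blocks. Let $e_t$ be its number of edges and $d_t$ its degree function. Each of its vertices $u$ joins next with probability $1/\nu$. This removes at least $\frac12\sum_{w}d_t(w)$ edges, where $w$ ranges over the neighbors of $u$ in this graph. The expected loss is thus at least $\frac1{2\nu}\sum_wd_t(w)^2\ge2e_t^2/\nu^2$. By Jensen's inequality, $1/\E[e_t]$ grows by at least $2/\nu^2$ per step. So $\E[e_T]\le\nu^2/(2T)\le\nu D/K^5$. The revealed blocks touch at most $TQD=\nu D/K^5$ further edges.

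For stability, let $J_t(A)$ be the output of $t$ random steps from the alive set $A$. We claim that $\E|J_t(A)\triangle J_t(A')|\le|A\triangle A'|$ when both runs use the same string. We use induction on $t$. By the triangle inequality, we may assume $A'=A\setminus\{v\}$. Let $v$ have $d$ neighbors in $A$, and consider the first listed slot.
\begin{itemize}
\item If it is $v$, the outputs differ in $v$ and the new alive sets differ in $d$ slots.
\item If it is one of the $d$ neighbors, the two runs coincide.
\item Otherwise both runs act alike, and the alive sets still differ only in $v$.
\end{itemize}
The expectation is at most $((1+d)+(M-1-d))/M=1$, which proves the claim.

If $Z$ covers the edges on which $X$ and $Y$ differ, then their runs from $C\setminus Z$ coincide. This gives (i) with constant $2$. Changing one word of $\pi$ changes that step's output in at most $2$ slots and the alive set in at most $2\theta+2$ slots. This gives (ii).
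\end{proof}

\begin{lemma}\label{lem:implementation}
There is a constant $c$ such that, for $\tau=K^c$, a phase runs in $O(1)$ rounds of uniform linear \mpc\ with global space $O(n+mK^c)$.
\end{lemma}
\begin{proof}
Use the greedy scheme with $r=10$, so that $\beta=K^{O(1)}$. For large $c$, every window has $q\ge\beta$. Then $L\le q^3\le n^{0.3}$ and $Ls\le6n/q^7$. There are $O(\log^3n)$ possible triples $(K,M,q)$, so the lists for all of them fit on one machine.

Every machine finds the lexicographically first lists that satisfy the bounds in the proof of Lemma~\ref{lem:stable}. It need only check lifts with at most $4\lambda_0\theta q^2s\le Ls$ edges, since larger lifts have $y\ge\lambda_0s\ge F_i$. All minima and expectations are computed by enumeration. The search therefore uses $O(n)$ words.

Consider stage $i$ in one window, and write $P=P_{a,i-1}$. Each of the $L^{r-1}$ fillings of the columns other than $i$ defines a lift $H$ whose free coordinate is the $i$-th digit. A machine holding $H$ can compute its contribution to \textit{all} $L$ scores. For a uniform row, $e(H)=q^2\E[e(H[\phi])]$, and $e(X)\le\theta\Phi_{i-1}(X)$. By the replacement argument of Lemma~\ref{lem:scores}, the lifts have $O(\theta q^2P)$ edges on average. Their total size, including $L$ results for each, is $O(\theta\beta^rQ^2P)$. By Lemma~\ref{lem:phase}, this sums to $O(\theta\beta^rm)=O(mK^c)$ over the batch.

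To build the lifts, each edge of $G$ counts its copies in them. Prefix sums assign ranges of copies to machines, which generate them. Sorting then groups the copies by lift.

A lift with more than $n$ edges may not fit on a machine. For such a lift, we replace $\tilde F_i$ by the upper bound $\lambda_0s\ge F_i$, and we sum the term $z$ edge by edge. By Markov's inequality, this affects an $O(\theta q^2P/n)$ fraction of the lifts. It adds $O(\lambda_0\theta q^2sP/n)=O(P)$ to each score, so Lemma~\ref{lem:scores} remains true.

The conflict tables have $O(n^{0.6}\log^2n)$ entries and are sums over edges, so they can be aggregated. For extraction, we clean $X[C]$ by counting degrees and collect the result, which has at most $\theta s\le n$ edges. All terms of \eqref{eq:final} are then evaluated in global space $O(n+\beta^2m)$.
\end{proof}

\subparagraph{Bounding Total Runtime}
It remains to choose $K$ in each phase.

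\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $m_0$ be the initial number of edges. While $m>n$, let $K$ be the largest power of two with $K^{c+1}\le\min\{m_0/m,\,m/n\}$. If $K<\log n$, apply Lemma~\ref{lem:luby}(a). This happens only when $m$ is within a $\poly(\log n)$ factor of $m_0$ or of $n$, hence $O(\log\log n)$ times.

Otherwise, run a phase. It uses $O(n+m_0)$ global space and leaves $O(m/K)+nK^c=O(m/K)$ edges. Write $x=\log(m_0/m)$ and $y=\log(m/n)$. Their sum is fixed and at most $\log n$, and a phase moves $\Omega(\min\{x,y\})$ from $y$ to $x$. So $x$ grows geometrically until it passes $y$, and then $y$ shrinks geometrically. After $O(\log\log n)$ iterations, one machine can finish.

The Congested Clique simulates this algorithm, which suffices if $\log\Delta\ge\log^{1/3}n$. For smaller $\Delta$ we follow the approach of \cite{CDP21a,CDP21b}. Color $G^2$ with $\Delta^2+1$ colors in $O(1)$ deterministic rounds \cite{CDP20}. The analysis of Lemma~\ref{lem:luby}(a) needs independence only between vertices at distance at most two. By hashing colors, a step thus needs $O(\log\Delta)$ random bits. After $O(\log\Delta)$ independent steps, at most $n$ edges remain in expectation. There are $2^{O(\log^2\Delta)}\le n$ seed sequences. In $O(\log\log\Delta)$ rounds, each vertex collects its ball of radius $O(\log\Delta)$, which has size $n^{o(1)}$. It then sends its final degree under the $t$-th sequence to processor $t$. We use the best sequence and collect the remaining graph.
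\end{proof}

\section{Deterministic MIS in Sublinear MPC}\label{sec:sublinear}
We keep the phase of Section~\ref{sec:algorithm} and change the scheme. We first give a rule that can be evaluated on small balls.

In the \textit{Luby rule}, $j=80\log K$. The string $\pi$ marks each candidate with probability $p$ and gives it a uniform rank in $[R]$, where $R\in[4n,8n)$ is a power of two. The layers are processed in order. A marked slot of the current layer is \textit{active} if it has no neighbor in $J$. It joins $J$ if its rank is strictly smaller than those of its active neighbors in that layer. Whether a slot is in $J$, or is adjacent to $J$, depends only on the marked candidates that it reaches in at most $2j$ steps through marked candidates.

\begin{lemma}\label{lem:lubyrule}
For every $\kappa\ge K^{10}$ and a uniform array, the Luby rule leaves $O(\nu D/K^5)$ edges of the window in expectation. For $\kappa=K^{10}$, it is $\theta^{3j}$-stable.
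\end{lemma}
\begin{proof}
Stability follows from the locality just noted. For progress, consider the residual graph of the window before a layer, and say it has $e$ edges. Each vertex is selected and marked in this layer with probability $1/Q'$, where $Q'=Q/p=D/K^{10}$.

Let $(u,v)$ be an ordered adjacent pair whose residual degrees satisfy $\delta:=\deg(u)+\deg(v)\ge Q'$. Consider the event that $u$ is the only vertex of $N(u)\cup N(v)$ that is selected and marked with rank at most $\lfloor RQ'/(2\delta)\rfloor$. By a union bound, it has probability at least $\frac1{4\delta}\cdot\frac12$. It makes $u$ join, and so removes $v$. For fixed $v$, these events are disjoint.

Each removed edge is counted at most twice. So each edge with $\delta\ge Q'$ contributes at least $\frac12(\deg(u)+\deg(v))/(8\delta)=\frac1{16}$ to the expected loss. At most $\nu Q'$ edges have $\delta<Q'$. Thus $e-\nu Q'$ shrinks by a factor $15/16$ per layer in expectation. After $j$ layers, the expected number of edges is at most $\nu D/K^5+\nu Q'$.
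\end{proof}

Lemmas~\ref{lem:stable} and~\ref{lem:lubyrule} give the scheme for Theorem~\ref{thm:advice}. Its lists are too large for one machine. We now build a second scheme from lists that a small machine can find.

A \textit{test of length $\ell$} is a program of at most $\ell$ bits that names at most $\ell$ slots, reads their values, and accepts or rejects using $\ell^2$ bits of space.

\begin{lemma}\label{lem:tests}
Let $\ell\ge\log n$, and let $\Sigma$ be a set whose size is a power of two and at most $\poly(n)$. Using $O(\ell^5)$ words, one can find and store $\ell^4$ maps $S\to\Sigma$ with the following property. Every test of length $\ell$ accepts a random listed map and a uniform map with probabilities that differ by at most $1/\ell$.
\end{lemma}
\begin{proof}
Draw the maps independently from an $\ell$-wise independent family, whose members take $O(\ell)$ words \cite{ABI86}. On each map, a test has exactly its uniform acceptance probability. By Hoeffding's inequality, the list fails for a given test with probability at most $2e^{-2\ell^2}$. There are fewer than $2^{\ell+1}$ tests. So a good list exists, and we find one by enumerating lists, tests, and inputs.
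\end{proof}

\subparagraph{The Tree Experiment}
Set
\[
b=K^{13},\qquad k=b^{2j+3},\qquad\kappa=\tau=k^7,\qquad d=K^2D/Q .
\]
Then $k^7\le d\le2^rK^2\kappa$ and $pd=K^{12}$. A \textit{probe at scale $d$} from a vertex $w$ draws $t\in[d]$ uniformly. It returns the $t$-th neighbor of $w$, or $\bot$ if there is none. A probe from $\bot$ returns $\bot$. A probe from a vertex of degree above the scale \textit{aborts}.

Take the complete $b$-ary tree of depth $2j+2$, which has at most $k$ nodes. Map its root to a slot $w\in W_1$ of a pattern $X$. Map every other node to the result of an independent probe at scale $d$ from the image of its parent. The \textit{view} records which nodes are mapped to $\bot$. For the internal nodes, it also records the layers of their images, and which pairs of images are equal or adjacent.

The \textit{value} of the experiment is $1$ if a probe aborts, or if some node is \textit{crowded}, meaning that more than half of its children are not mapped to $\bot$. Otherwise, the value is the probability that the following procedure accepts the view.
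\begin{enumerate}
\item Let $w'$ be the image of the root's first child. Reject unless $w'\in W_2$.
\item Search breadth-first from $\{w,w'\}$, to distance $2j$, through marked candidates. To process a slot, draw a Poisson number with mean $-d\ln(1-p)$ and inspect that many unused children of its node. Accept if there are too few children. Mark each candidate among their images that is not adjacent to a previously processed slot.
\item Give the marked slots random ranks and run the Luby rule. Accept if neither $w$ nor $w'$ is adjacent to its output.
\end{enumerate}
By Poisson thinning, Step 2 marks each undecided candidate neighbor independently with probability $p$. So the procedure simulates the Luby rule around $w$ and $w'$ exactly, unless it runs out of children. The Poisson mean is at most $2K^{12}$, so running out has probability $ke^{-\Omega(b)}=n^{-\omega(1)}$.

Let $F(X)$ be $d$ times the sum, over $w\in W_1$, of the expected value of the experiment. Let $\T$ be the list of Lemma~\ref{lem:tests} with $\Sigma=[q]$ and $\ell=(qd)^3$. The next lemma is the depth reduction. It shows that $\T$ preserves $F$, although the experiment can reach a part of a lift that is much too large for any test to describe.

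\begin{lemma}\label{lem:depth}
For every lift $H$, the means of $F(H[\phi])$ over $\T$ and over all rows differ by $O(ds/k)$.
\end{lemma}
\begin{proof}
Let $\phi$ follow either distribution, and put $B=\{(\sigma,\phi(\sigma)):\sigma\in S\}$. A \textit{$B$-probe} is a probe at scale $d$ in the subgraph induced by $B$. An \textit{$H$-probe} is a probe at scale $qd$ in $H$. Let $g(w)$ be the expected value of the experiment from $w$ when all probes are $H$-probes. We show that $\E[F(H[\phi])]$ is within $O(ds/k)$ of
\[
F^*=\frac dq\sum_{w\in W_1\times[q]}g(w),
\]
which does not depend on the distribution of $\phi$. Call the vertices of $B\cap(W_1\times[q])$ \textit{roots}. Since $\Pr[w\in B]=1/q\pm1/\ell$, the expectation of $d\sum_{\text{roots }w}g(w)$ is $F^*\pm dsq/\ell$. It remains to show that switching from $H$-probes to $B$-probes changes the sum of the values over all roots by $O(s/k)$ in expectation.

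Order the tree breadth-first, with siblings consecutive, and switch the probes in this order. Consider the moment when the children of a node $x$ are switched. The image $w$ of $x$ was produced by $B$-probes. We may assume that there was no abort on the way and that $w\ne\bot$, since otherwise nothing changes.

\textit{Case 1: $\deg_H(w)>\frac34qd$.} Call $w$ \textit{bad} if it has fewer than $\frac23d$ neighbors in $B$. This event implies that a test naming $\frac34qd$ of its neighbors accepts. By a Chernoff bound and Lemma~\ref{lem:tests}, a fixed $w$ is bad with probability at most $2/\ell$. If $w$ is not bad, switch all children of $x$ at once. Both before and after, there is an abort or $x$ is crowded with probability $1-e^{-\Omega(b)}$. The expected value changes by $e^{-\Omega(b)}$.

\textit{Case 2: $\deg_H(w)\le\frac34qd$.} Switch one child $y$ at a time. All probes below $y$ are still $H$-probes, and we fix their random numbers $\omega$. The image $u$ of $y$ then determines the images in its whole subtree. Condition also on all images outside this subtree, which are independent of $u$ and $\omega$ given $w$. If there is an abort outside, nothing changes. Otherwise the value is a function $\psi(u)\in[0,1]$.

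We place $\psi$ in a small family that depends only on $H,w,y,\omega$. For each $u\in N_H(w)$, record whether its subtree aborts. If it does not, record the images in the subtree, and list all neighbors of the images of its internal nodes. These images have degree at most $qd$, so the record has $O(k(qd)^2\log n)=o(\ell)$ bits. Given the record, $\psi$ is determined by two further pieces of data:
\begin{itemize}
\item the view restricted to the nodes outside the subtree;
\item for each outside node, its image if this occurs in the record, and otherwise the fact that it does not.
\end{itemize}
Indeed, an unrecorded vertex is neither equal nor adjacent to the image of any internal node in a subtree that does not abort. Let the family contain the function obtained from every possible choice of these data, and the constant function $1$. It has $2^{O(k^2)}$ members, as $k\ge\log n$.

Call $w$ \textit{bad for $(y,\omega)$} if some member $\psi$ of the family violates
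\begin{equation}\label{eq:sample}
\Bigl|\frac1d\sum_{u\in N_H(w)\cap B}\psi(u)-\frac1{qd}\sum_{u\in N_H(w)}\psi(u)\Bigr|\le\frac1{k^2}.
\end{equation}
For uniform $\phi$, the first sum consists of independent $[0,1]$-valued terms, one per slot, and has mean at most $d$. So $w$ is bad with probability at most $2^{O(k^2)}\exp(-d/(3k^4))\le1/\ell$, using $d\ge k^7$. A program containing the record can enumerate the family and check \eqref{eq:sample}. This is a test of length $\ell$. Hence, under either distribution, $w$ is bad with probability at most $2/\ell$.

If $w$ is not bad, then \eqref{eq:sample} with $\psi=1$ shows that $w$ has at most $d$ neighbors in $B$. It also shows that the probability of $\bot$ changes by at most $1/k^2$. So neither kind of probe from $w$ aborts, and the switch changes the expected value by at most $2/k^2$.

\textit{Summing the errors.} For fixed $\phi$, let the \textit{load} of $w$ be the probability that $x$ is mapped to $w$ with no abort on the way, summed over all roots. The loads sum to at most $s$. By induction on the depth of $x$, the load of $w$ is at most $\max\{1,|N_H(w)\cap B|/d\}$. This is because only vertices with at most $d$ neighbors in $B$ pass on load, and they pass a $1/d$ fraction to each neighbor. In both cases, a bad vertex therefore has load at most $q$. There are $sq$ vertices and at most $k$ switches. The expected total error is at most
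\[
k\Bigl(se^{-\Omega(b)}+\frac{2s}{k^2}+sq\cdot q\cdot\frac2\ell\Bigr)=O(s/k).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:localscheme}
There is a scheme with the above list $\T$ and with $F_i=\tilde F_i=F$ for all $i$. Its lists can be found and stored in $O((qd)^{15})+d^{O(j)}$ words.
\end{lemma}
\begin{proof}
The frequency bound in (S1) follows from Lemma~\ref{lem:tests}, since $1/\ell\le1/(4q^2)$. The error in Lemma~\ref{lem:depth} is at most $\frac14\kappa s/K^7\le\frac14z(X)$. Together these give (S1). Property (S2) is trivial.

For a uniform array, expected degrees are at most $d/K$. So all degrees are at most $d/4$ with probability $1-n^{-\omega(1)}$. In that case no probe aborts, and crowding has probability $n^{-\omega(1)}$. Each neighbor $w'$ of the root is chosen with probability $1/d$. Hence $F(X)\le\E_\pi[\res(X,J(X,\pi))]+o(1)$, where $J$ is the Luby rule. Now Lemma~\ref{lem:lubyrule} and \eqref{eq:witness} give (S3).

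To define $J_\pi$, delete the candidates with more than $d$ candidate neighbors and run the Luby rule on the rest. Consider an edge $ww'$ between $W_1$ and $W_2$ whose endpoints have degree at most $d$. Whether $\res(X,J_\pi)$ counts this edge is a test on $\pi$ of length at most $\ell'$, for some $\ell'=d^{\Theta(j)}$. Let $\Pi$ be the list of Lemma~\ref{lem:tests} for length $\ell'$. Each slot is then marked in at most a $p+1/\ell'\le2p$ fraction of $\Pi$.

With uniform witnesses, every $w\in W_1$ has at most $d$ neighbors in $W_2$, with probability $1-n^{-\omega(1)}$. Assume this holds. If $\deg_X(w)>d$, then $w$ contributes $d$ to $F(X)$, which pays for all its edges to $W_2$. Otherwise, each edge $ww'$ contributes the expected value of the experiment given that the first child is mapped to $w'$. This value is $1$ if $\deg_X(w')>d$. If not, it is at least the probability, over a uniform $\pi$, that $\res(X,J_\pi)$ counts the edge. Indeed, the deletions matter only if the search finds a deleted slot, and then a probe aborts. Therefore
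\[
\avg_{\pi\in\Pi}\res(X,J_\pi)\le F(X)+e(X)/\ell'\le\Phi_r(X),
\]
which proves (S4).
\end{proof}

We finish the low-degree vertices with a result of Fischer, Giliberti, and Grunau \cite[Theorem~1.2]{FGG23}. It states that an MIS of a graph of arboricity $\lambda$ can be computed deterministically in $O(\log\lambda+\log\log n)$ sublinear \mpc\ rounds, with $O(n^{1+\eps}+m)$ global space.

\begin{proof}[Proof of Theorems~\ref{thm:uniform} and~\ref{thm:advice}]
Both algorithms repeat the following with a fixed $K$. Run a phase on the current graph. Then set aside all surviving vertices whose degree at the start of the phase was below $\tau$. By Lemma~\ref{lem:phase}, the graph is empty after $O(\log n/\log K)$ phases.

A vertex that is set aside has fewer than $\tau$ neighbors among the vertices set aside at the same time or later. So these vertices induce a graph of arboricity at most $\tau$. Delete those that are adjacent to the output, and apply \cite{FGG23} to the rest. We show below that a phase takes $O(\log j)=O(\log\log n)$ rounds. The total number of rounds is then
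\begin{equation}\label{eq:rounds}
O\Bigl(\frac{\log n}{\log K}\cdot\log\log n+\log\tau\Bigr).
\end{equation}

Let $\delta>0$ be a sufficiently small constant, depending on $\alpha$ and $\eps$. Take $r=\lceil1/\delta\rceil$, so that $q\le n^\delta$. In each stage, we build all $L^{r+1}$ patterns of each window explicitly. Each edge obtains the $O(jL)$ table entries for the slots of its endpoints' blocks. Its copies are then counted and generated as in Lemma~\ref{lem:implementation}. In both parameter settings below, $L,|\Pi|\le n^{O(\delta)}$. So the scores and conflict tables fit on one machine, and aggregating the conflict tables takes $mn^{O(\delta)}$ space.

\textit{Theorem~\ref{thm:uniform}.} Use the scheme of Lemma~\ref{lem:localscheme}. Here $d^j=2^{O(\log^3K)}$, so we can choose $\log K=\Theta(\log^{1/3}n)$ with $d^j\le n^\delta$. Every machine finds the lists by itself. The contribution of a root to $F$ is determined by its ball of radius $2j+1$ among the slots of degree at most $d$, together with their degrees. We collect these balls and enumerate the outcomes of the experiment. The sets $J_\pi$ are computed from balls in the same way. There are polynomially many patterns, and $\log\tau=O(\log^2K)$. So \eqref{eq:rounds} gives the theorem.

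\textit{Theorem~\ref{thm:advice}.} Use the scheme of Lemmas~\ref{lem:stable} and~\ref{lem:lubyrule}, with $\kappa=\tau=K^{10}$. Here $\beta=2^{O(\log^2K)}$, so we can choose $\log K=\Theta(\sqrt{\log n})$ with $\beta^r\le n^\delta$. The advice consists of the lists for the $O(\log^2n)$ possible pairs $(M,D)$, and takes $n^{1+O(\delta)}$ words.

By the proof of Lemma~\ref{lem:scores}, the patterns of a window have average size $O(\theta P_{a,i-1})$. Since $L^{r+1}=L\beta^rQ^2$, Lemma~\ref{lem:phase} bounds their total size over the batch by $mn^{O(\delta)}$. To evaluate $\tilde F_i$, clean each pattern by counting degrees. Then collect the balls of radius $2j+1$ in $X^\circ$, along with their entries in all strings of $\Pi$. This takes $\beta\theta^{O(j)}=n^{O(\delta)}$ space per slot. The sets $J_\pi$ are computed likewise. The global space is $O(n^\eps(n+m))$, and \eqref{eq:rounds} gives the round bound.
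\end{proof}

\end{document}
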